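\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\title{Geodesic completeness for the $2+1$ Einstein-Vlasov equations with large data, in the asymptotically flat and compact cases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\maketitle

\begin{abstract}
We prove geodesic completeness for the Einstein-Vlasov equations in dimension $2+1$, with massive or massless particles, for initial data of any size and without symmetry. Maximal asymptotically flat data with compactly supported matter have a causally geodesically complete development. On a compact surface, data with non negative mean curvature have a future complete development if the genus is at least two, if the genus is one and matter is present, or if the genus is zero and the total rest mass exceeds the sharp value $4\pi$.
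\end{abstract}

\section{Introduction}
The Cauchy problem for the Einstein equations can be solved for a short time, and the main question is whether singularities appear later. We study this question in dimension $2+1$, when the source is a gas of collisionless particles. Our aim is to prove that no singularity forms, however large and concentrated the initial distribution is.

For the Einstein-Vlasov equations in dimension $3+1$, Minkowski space-time is stable (see \cite{fjs}, \cite{lt}, \cite{taylor}), while large data are mostly understood under symmetry assumptions (see \cite{andreasson}). In dimension $2+1$, vacuum solutions are flat. Their global structure was described by Mess \cite{mess} and by Andersson, Moncrief and Tromba \cite{amt}. With Vlasov matter the problem is infinite dimensional. It was studied by Fajman, who proved future completeness for small data with massive particles on surfaces of genus at least two \cite{fneg}, and for perturbations of particular expanding solutions on the torus and the sphere \cite{fpos}. He also found complete and recollapsing models with massless particles \cite{ftop}. To our knowledge, the problem was open for large data without symmetry, both on compact surfaces and on $\R^2$.

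A second motivation comes from the $3+1$ vacuum equations with a space-like translational Killing field, which reduce to the $2+1$ Einstein equations coupled to a wave map. Their asymptotically flat solutions are conjectured to be geodesically complete (see the discussion in \cite{hstab}). This holds for cylindrically symmetric data \cite{bcm} and for small data \cite{hstab}. Huneau and Luk \cite{hl} showed that high frequency oscillations of the wave map turn, in the limit, into a massless Vlasov field. Our result gives completeness, with no restriction on the size, for the system obtained when this field carries all the energy. It does not prove the vacuum conjecture itself.

Our asymptotic conditions come from the construction of asymptotically flat data on $\R^2$ by Huneau \cite{hII}. She expands the solutions of the constraint equations far enough to see all the global charges: deficit angle, linear momentum, center of mass and angular momentum. Her idea is to leave the mean curvature free up to infinity. A tail of size $1/r$ is harmless, because the Hamiltonian constraint sees the second fundamental form only through its determinant, and the tail can be tuned to meet the orthogonality conditions. We also modify the mean curvature far out, in order to gain a sign. We join the initial surface to a hyperboloid, which bends it towards the future. The end can then be closed up into a compact expanding surface, which absorbs the charges. On that surface, the mean curvature becomes a deformation parameter and the determinant becomes the time coordinate.

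Two ideas are borrowed from other works. The convexity of Lorentzian distance functions under a sign condition on the curvature is classical (see \cite{eg}, \cite{ah}). Foliations by surfaces whose second fundamental form has constant determinant were constructed in space-times of constant curvature by Barbot, B\'eguin and Zeghib \cite{bbz}. The new point is that a convex Cauchy surface bounds the momenta of all the particles in its past, and therefore the full curvature tensor.

\subsection{The Einstein-Vlasov equations}
Let $(M,\mathbf g)$ be a time oriented Lorentzian manifold of dimension three. We write $\ps{\cdot}{\cdot}$ for $\mathbf g$, $D$ for its connection, $R$ for its curvature and $\mathbf G$ for its Einstein tensor. We fix a mass $m\geq0$. The unknown $f\geq0$ is a function on the bundle of non zero, future directed vectors $p$ with $\ps pp=-m^2$. The Vlasov equation says that $f$ is constant along the geodesic flow. Writing $p=(p^0,\bar p)$ in an orthonormal frame, the Einstein equations read
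\begin{equation}\label{einstein}
\mathbf G(X,Y)=\int f\,\ps pX\ps pY\frac{d\bar p}{p^0}.
\end{equation}
In dimension three $\mathbf G$ determines $R$. If $\times$ is the Lorentzian cross product, we have for all vectors $X,Y$
\begin{equation}\label{sign}
\ps{R(X,Y)Y}{X}=\mathbf G(X\times Y,X\times Y)\geq0.
\end{equation}

\subsection{Constraint equations}
Let $\Sigma$ be a space-like surface, with induced metric $g$, Gauss curvature $\kappa_g$ and future unit normal $n$. Its shape operator is $A=Dn$, so that $\tr A>0$ means expansion. This sign is opposite to the one in \cite{hII}. An initial data set is a triple $(g,A,f)$ such that
\begin{align}
\label{ham}\kappa_g+\det A&=\mu,&\mu&=\int f\,p^0\,d\bar p,\\
\label{mom}d(\tr A)-\operatorname{div}A&=\int f\,\bar p\,d\bar p.
\end{align}
All our data are smooth. We always assume that $f$ is compactly supported, and that its support avoids $\bar p=0$ when $m=0$. The measure $f\,d\bar p\,dv_g$ is carried by the geodesic flow from one Cauchy surface to another. Its total mass $\mathcal N$ is the number of particles.

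\section{Preliminaries}

\subsection{The Cauchy problem}
Surfaces are connected and orientable, and Cauchy surfaces are smooth and space-like. We use the following standard facts (see \cite{cb}, \cite{cbg}, \cite{ring}, and \cite{sved} for $m=0$).
\begin{itemize}
\item An initial data set has a unique maximal globally hyperbolic development, which we simply call its development. It is also the development of the data induced on any of its Cauchy surfaces.
\item Every globally hyperbolic development of an open subset of the data embeds into it.
\item (Cauchy stability.) Let the surface be compact, and let a sequence of data converge in $C^\infty$, with $f$ supported in a fixed compact set. Then, up to diffeomorphisms fixing the initial surface, the solutions converge in $C^\infty$ on any region of the limit development lying between two Cauchy surfaces.
\end{itemize}

\subsection{Convexity of the distance functions}\label{secdist}
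In this subsection $M$ is a development with compact Cauchy surfaces, and $\dist$ is the Lorentzian distance. A Cauchy surface is called \emph{convex} if $A\geq0$.

Let $\Sigma$ be any Cauchy surface, let $h_0>0$ satisfy $A\leq h_0^{-1}\Id$ on $\Sigma$, and let $S$ be a convex Cauchy surface. We define the continuous functions
$$h=h_0+\dist(\Sigma,\cdot)\ \text{ on }J^+(\Sigma),\qquad d=\dist(\cdot,S)\ \text{ on }M.$$
Thus $d=0$ on $J^+(S)$. At $x\in J^+(\Sigma)$, the letter $\xi$ stands for the future unit tangent of any longest geodesic from $\Sigma$ to $x$. At $x\in J^-(S)$, the letter $\zeta$ stands for that of any longest geodesic from $x$ to $S$. We set $\xi=n$ on $\Sigma$ and $\zeta=n$ on $S$. A \emph{lower support} of a function at a point is a smooth function which lies below it near that point, with equality at the point.

\begin{lm}\label{support}
Let $c$ be a smooth curve through $x$, with velocity $X$ and covariant acceleration $W$ at $x$.
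\begin{enumerate}
\item If $x\in J^+(\Sigma)$, then $\frac12h^2\circ c$ has a lower support at $x$ with first derivative $-h\ps\xi X$ and second derivative at least $-\ps XX-h\ps\xi W$.
\item If $x\in J^-(S)$, then $d\circ c$ has a lower support at $x$ with first derivative $\ps\zeta X$ and second derivative at least $\ps\zeta W$.
\end{enumerate}
In particular $h^2$ is convex along causal geodesics in $J^+(\Sigma)$, and $d$ is convex along all geodesics of $M$.
\end{lm}
\begin{proof}
For a variation $V$ of a unit time-like geodesic $\gamma$, the second variation of the length is
\begin{equation}\label{second}
\int\left(\ps{R(V,\dot\gamma)\dot\gamma}{V}-|\dot V^\perp|^2\right)-\Big[\ps{D_VV}{\dot\gamma}\Big].
\end{equation}
The curvature term is non negative by \eqref{sign}. If an endpoint moves in a surface with normal $\dot\gamma$, then $\ps{D_VV}{\dot\gamma}=-\ps{AV}V$ there.

We vary a longest geodesic, with one endpoint on $c$ and the other on $\Sigma$ or $S$. The length of the varied curve is a lower support for the distance. We extend $X^\perp$ by parallel transport. In the first case we take $V^\perp=\frac{h_0+\sigma}{h(x)}X^\perp$, where $\sigma$ is the length from $\Sigma$. The first variation is $-\ps\xi X$, and \eqref{second} is at least
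$$-\frac{h-h_0}{h^2}|X^\perp|^2-\frac{h_0}{h^2}|X^\perp|^2-\ps\xi W=-\frac{|X^\perp|^2}{h}-\ps\xi W.$$
Since $\ps\xi X^2-|X^\perp|^2=-\ps XX$, the first claim follows. In the second case we take $V^\perp=X^\perp$ and use $A\geq0$ on $S$. If $x$ lies on $\Sigma$ or on $S$, the signed distance to that surface provides the support.

On $J^+(S)$, the function $0$ is a lower support of $d$. Finally, a continuous function on an interval is convex if it has at each point a lower support with non negative second derivative.
\end{proof}

Convexity gives the following inequality of Harnack type.

\begin{lm}\label{harnack}
Let $\varphi=c-d$, where $c$ is a constant. Let $\Omega$ be an open subset of a Cauchy surface and let $Q\subset\Omega$ be compact and connected. Assume that $\varphi\geq0$ on $\Omega$, and that at some point $y\in Q\cap J^-(S)$ we have $\varphi\leq C_0$ and $-\ps\zeta n\leq C_0$. Then every future causal geodesic with $\gamma(0)\in Q$ and $-\ps{\dot\gamma(0)}n=1$ satisfies
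$$\varphi(\gamma(\sigma))\leq C(1+\sigma),\qquad\sigma\geq0.$$
The constant $C$ depends only on $C_0$, $Q$, $\Omega$ and the geometry of $M$ near $\Omega$. It does not depend on $S$.
\end{lm}
\begin{proof}
The function $\varphi$ is concave along geodesics and non decreasing along future causal curves. Hence $\varphi\geq0$ on a fixed collar in the future of a neighborhood of $Q$. Along the geodesic tangent to $\zeta$ at $y$, it grows at rate at most $1$. This gives a point of the collar, at a definite distance from its boundary, where $\varphi\leq C_0+1$.

If $x$ is the midpoint and $x'$ an endpoint of a geodesic segment in the collar, then $\varphi(x')\leq2\varphi(x)$. A bounded number of such steps gives $\varphi\leq C$ on a parallel surface above a smaller neighborhood of $Q$. By monotonicity the bound holds below that surface. Thus $0\leq\varphi\circ\gamma\leq C$ on a fixed interval $[0,\sigma_0]$, and concavity does the rest.
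\end{proof}

\subsection{Asymptotically flat data}
\begin{df}\label{af}
An initial data set on $\R^2$ is asymptotically flat if $g=e^{2\lambda}\delta$ and if, for some $0<\alpha<1$ and $\ep>0$,
$$|\nabla(\lambda+\alpha\ln r)|+e^\lambda|A|=O(r^{-1-\ep})\quad\text{as }r\to\infty.$$
\end{df}
This is the behavior found in \cite{hII} when the tail vanishes. The number $2\pi\alpha$ is the deficit angle, and the condition $\alpha<1$ only says that the end is a cone.

We set $\beta=1-\alpha$. The spinning cone of \cite{djh} is the flat metric
\begin{equation}\label{cone}
-(dt+j\,d\theta)^2+d\rho^2+\beta^2\rho^2d\theta^2,\qquad\rho>|j|/\beta,\quad\theta\in\R/2\pi\mathbb Z.
\end{equation}
It is the pull-back of the Minkowski metric by $(t+j\theta,\rho\cos\beta\theta,\rho\sin\beta\theta)$. The next lemma is the passage to the center of mass frame.

\begin{lm}\label{exterior}
Outside a compact set, asymptotically flat data are induced on a graph $t=w(\rho,\theta)$, $\rho\geq\rho_0$, in a spinning cone, with $|dw|\to0$ as $\rho\to\infty$.
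\end{lm}
\begin{proof}
After a dilation of $\R^2$ we have $\lambda+\alpha\ln r\to0$. For large $r$, equations \eqref{ham} and \eqref{mom} are the Gauss and Codazzi equations for a surface in $\R^{1+2}$. The universal cover of the end therefore has an isometric immersion $\iota$ with shape operator $A$, and $\iota(r,\theta+2\pi)=P\iota(r,\theta)+v$ for a Lorentz transformation $P$ and a vector $v$.

Let $\mathsf R$ be the generator of spatial rotations. The orthonormal frame $e=(n,e_r,e_\theta)$ satisfies $e^{-1}de=\beta\mathsf R\,d\theta+O(r^{-1-\ep})$, where the error is measured with $\delta$. So $e$ converges as $r\to\infty$, locally uniformly in $\theta$, to a solution of $\partial_\theta e=\beta e\mathsf R$. After a Lorentz transformation, this limit is the polar frame at angle $\beta\theta$, and $P$ is the rotation of angle $2\pi\beta$. Since $P\neq\Id$, a change of origin gives $v=2\pi j\,\partial_t$ for some $j$.

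Integrating $\partial_r\iota=e^\lambda e_r$, we find that $\iota$ is asymptotic to $\beta^{-1}r^\beta(0,\cos\beta\theta,\sin\beta\theta)$, together with its first derivatives. Hence $\iota$ descends to a map into \eqref{cone}, whose projection on $(\rho,\theta)$ is a proper local diffeomorphism of degree one near infinity. Its image is a graph, and its normal tends to $\partial_t$.
\end{proof}

\section{Main results and outline of the proof}

\subsection{Main results}

\begin{thm}\label{mainaf}
Let $m\geq0$ and let $(g,A,f)$ be asymptotically flat initial data on $\R^2$ with $\tr A\geq0$. Then their development is future causally geodesically complete. If $\tr A=0$, it is causally geodesically complete in both time directions.
\end{thm}

\begin{thm}\label{maincomp}
Let $m\geq0$ and let $(g,A,f)$ be initial data on a compact surface $\Sigma$ with $\tr A\geq0$. Assume that
\begin{equation}\label{topo}
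\chi(\Sigma)<0,\qquad\text{or}\qquad\chi(\Sigma)=0\ \text{ and }\ f\not\equiv0,\qquad\text{or}\qquad\chi(\Sigma)=2\ \text{ and }\ m\mathcal N>4\pi.
\end{equation}
Then their development is future causally geodesically complete. Moreover there is $\ell_1$ such that, for each $\ell\geq\ell_1$, it contains a unique convex Cauchy surface $S_\ell$ with $\det A=\ell^{-2}$. These surfaces foliate $J^+(S_{\ell_1})$.
\end{thm}

\begin{rk}
Neither theorem requires a bound on $f$. For instance, let $F(x,\bar p)\geq0$ be any smooth function, even in $\bar p$ and with support as above. Let $\nu=\int Fp^0d\bar p$ and assume $0<\int\nu<2\pi$. Then $\lambda=-\frac1{2\pi}\ln|\cdot|*\nu$, $A=0$ and $f=e^{-2\lambda}F$ satisfy the assumptions of Theorem \ref{mainaf}.
\end{rk}

\begin{rk}
Theorem \ref{maincomp} covers all data of constant mean curvature which satisfy \eqref{topo}, up to a reversal of time. Some condition of expansion is necessary, by Hawking's singularity theorem. The value $4\pi$ cannot be lowered. Indeed a homogeneous isotropic solution $-dt^2+a^2g_{\mathbb S^2}$ satisfies $\ddot a<0$ and $4\pi(1+\dot a^2)=\int\mu$, and $\int\mu$ tends to $m\mathcal N$ as $a\to\infty$. It recollapses if $m\mathcal N<4\pi$.
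\end{rk}

\subsection{Outline of the proof}
We call \emph{$\ell$-surface} a convex Cauchy surface with $\det A=\ell^{-2}$. We construct these surfaces by a continuity argument.

\paragraph{The a priori estimate}
Between $\Sigma$ and a convex surface, Lemma \ref{support} gives two quantities which are monotone along each particle. One bounds its energy from below and the other from above. We show that the two frames in which they are measured are comparable. This bounds the curvature, and then all its derivatives.

\paragraph{The continuity argument}
The equation $\det A=\ell^{-2}$ has an invertible linearization and a second order estimate. So $\ell$-surfaces persist when $\ell$ and the data vary, as long as they do not touch $\Sigma$. The Gauss-Bonnet formula keeps them far from $\Sigma$ when $\ell$ is large. To start the argument, we raise the mean curvature of the data, and add matter to preserve \eqref{ham}, until $\Sigma$ can be made umbilic.

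\paragraph{The asymptotically flat case}
We close up the data at a distance $L$ and apply Theorem \ref{maincomp}. We then show that a given geodesic cannot detect the modification before an affine time of order $\sqrt L$.

\medskip
Section \ref{secapriori} contains the a priori estimate and Section \ref{secdet} the continuity argument. Theorems \ref{maincomp} and \ref{mainaf} are proved in Sections \ref{seccomp} and \ref{secaf}.

\section{The past of a convex surface}\label{secapriori}
We keep the notation of Section \ref{secdist}, we assume $S\subset J^+(\Sigma)$, and we set
$$\mathcal R=J^+(\Sigma)\cap J^-(S),\qquad\Lambda=\frac1{h_0}\max_Sh.$$
On $\mathcal R$ we have $h_0\leq h\leq h_0\Lambda$.

\begin{prp}\label{apriori}
There is a smooth future unit time-like vector field $U$ on $\mathcal R$ with the following properties, where norms are taken with the Riemannian metric $\mathbf g+2U^\flat\otimes U^\flat$.
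\begin{enumerate}
\item The vectors $\xi$ and the normal of $S$ are bounded, and so are the lengths of causal curves in $\mathcal R$.
\item On the support of $f$, $|p|$ and $|p|^{-1}$ are bounded.
\item For each $k$, the tensors $D^kU$ and $D^kR$, and the horizontal and vertical derivatives of $f$ of order $k$, are bounded.
\end{enumerate}
The bounds depend only on $k$, on $h_0$, on an upper bound for $\Lambda$ and on the data on $\Sigma$. They are uniform when these data vary in a compact family.
\end{prp}

The proof rests on the following lemma.

\begin{lm}\label{energy}
We have $-h\ps\xi\zeta\leq h_0\Lambda$ on $\mathcal R$. Let $p$ be the velocity of a future causal geodesic, and let $E$ be the value of $-\ps pn$ on $\Sigma$. Then, in $\mathcal R$,
\begin{equation}\label{pinch}
\frac{h_0}hE\leq-\ps\xi p\leq4\Lambda^2E.
\end{equation}
\end{lm}
\begin{proof}
Let first $x\in S$, and set $\Gamma=-\ps\xi n$ at $x$. A unit geodesic $c$ of the surface $S$ has acceleration $\ps{A\dot c}{\dot c}n$ in $M$. Since $A\geq0$, Lemma \ref{support} shows that $h^2(c(\sigma))+\sigma^2$ is convex. We choose $c(0)=x$, and $\dot c(0)$ such that $-h\ps\xi{\dot c(0)}=b$, where $b=h(x)\sqrt{\Gamma^2-1}$. Then
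$$h^2(c(\sigma))\geq h(x)^2+2b\sigma-\sigma^2.$$
At $\sigma=b$ the right-hand side is $h(x)^2\Gamma^2$. Hence $h\Gamma\leq h_0\Lambda$ on $S$.

Along a causal geodesic, $-h\ps\xi p$ is the slope of a lower support of the convex function $\frac12h^2$. It is therefore non decreasing, whatever the choices of $\xi$. This gives the first inequality in \eqref{pinch}. Applied to the geodesic tangent to $\zeta$, which reaches $S$ with velocity $n$, it also gives $-h\ps\xi\zeta\leq h_0\Lambda$. In particular $-\ps\xi\zeta\leq\Lambda$.

In the same way, the convexity of $d$ shows that $-\ps\zeta p$ is non increasing. For future unit time-like vectors $u,u'$ and a future causal vector $p$, we have
\begin{equation}\label{boost}
-\ps up\leq2\ps u{u'}\ps{u'}p.
\end{equation}
We use this once on $\Sigma$ and once at the current point, and obtain $-\ps\xi p\leq-2\Lambda\ps\zeta p\leq4\Lambda^2E$.
\end{proof}

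\begin{proof}[Proof of Proposition \ref{apriori}]
By Lemma \ref{energy} and \eqref{boost}, all the vectors $\xi$ and $\zeta$ at a point define uniformly equivalent norms. We use these norms for the moment. Along a causal curve $c$, the function $h$ increases at rate at least $-\ps\xi{\dot c}$, which bounds the length of $c$. This gives the first claim, and \eqref{pinch} gives the second. Since $f$ is bounded by its initial maximum, \eqref{einstein} shows that $R$ is bounded.

Let $\tilde f$ be an auxiliary solution of the Vlasov equation, with mass $1$, which does not enter \eqref{einstein}. On $\Sigma$ we take for it a fixed smooth non negative compactly supported function of $p^0$, equal to $1$ for $p^0\leq2\Lambda$. By \eqref{pinch}, its support is bounded, and $\tilde f=1$ wherever $-\ps\xi p\leq2$. Hence the smooth vector field $\int\tilde f\,p\,d\bar p/p^0$ is bounded, and its Lorentzian length is bounded below. We normalize it to get $U$. The norm defined by $U$ is equivalent to the previous ones.

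We estimate derivatives on the bundle of orthonormal frames. Let $Z$ range over the three canonical horizontal vector fields $B_a$ and the three canonical vertical ones. Their brackets are linear combinations of the $Z$, whose coefficients are constants or components of $R$. Fix a point $p_*$ of the mass shell in $\R^{1+2}$, on which the Lorentz group acts transitively, and set $\hat f(e)=f(ep_*)$. The Vlasov equation reads $B\hat f=0$, where $B=p_*^aB_a$. Commuting with a product $Z^I$ of at most $k$ fields, we get
\begin{equation}\label{commute}
BZ^I\hat f=\sum_{|I'|\leq k}c_{II'}Z^{I'}\hat f,
\end{equation}
where the $c_{II'}$ involve only the components of $R,\dots,D^{k-1}R$. The same holds for $\tilde f$.

The integral curves of $B$ are parallel frames along geodesics. On the supports of $f$ and $\tilde f$, they have bounded affine length. As long as these frames stay bounded, Gronwall's lemma applied to \eqref{commute} bounds the derivatives of order $k$ in terms of $R,\dots,D^{k-1}R$.

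For $\tilde f$ the frames do stay bounded, because the unit time-like vector $ep_*$ does. The case $k=1$ then bounds $DU$. Now let $X$ be parallel along a causal curve $c$. We have $|\frac d{d\sigma}\ps XU|\leq C|\dot c||X|$ and $|X|^2=\ps XX+2\ps XU^2$. So parallel transport is bounded along all causal curves, and the argument applies to $f$ too, even when $m=0$.

Finally, $D^k\mathbf G$ and the derivatives of order $k$ of the current of $\tilde f$ are integrals, over bounded sets of momenta, of horizontal derivatives of order $k$. The third claim follows by induction on $k$.
\end{proof}

\section{The equation $\det A=\ell^{-2}$}\label{secdet}
In this section we consider data $(g_s,A_s,f_s)$, $0\leq s\leq1$, on a compact surface $\Sigma$. We assume that they all satisfy \eqref{topo}, and that they depend continuously on $s$ in $C^\infty$, with $f_s$ supported in a fixed compact subset of the mass shell. We call $M_s$ their developments, and we choose $h_0$ independent of $s$.

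\begin{prp}\label{continuity}
Assume that $\Sigma$ is an $\ell_0$-surface in $M_1$. Then there is $\ell_1$ such that, for all $\ell\geq\ell_1$, $M_0$ contains an $\ell$-surface in $I^+(\Sigma)$.
\end{prp}

We deduce it from three statements, whose proofs occupy Sections \ref{secopen}, \ref{secfar} and \ref{secclosed}.

\begin{prp}\label{open}
Let $S$ be an $\ell$-surface in $M_s$. For $(s',\ell')$ near $(s,\ell)$, there is an $\ell'$-surface in $M_{s'}$ close to $S$. For $s'=s$, it depends smoothly on $\ell'$ and moves to the future with positive lapse as $\ell'$ increases.
\end{prp}

\begin{prp}\label{far}
There are constants $c,C>0$, independent of $s$ and $\ell$, such that for any $\ell$-surface $S\subset J^+(\Sigma)$ in $M_s$, and any future causal geodesic with $\gamma(0)\in\Sigma$ and $-\ps{\dot\gamma(0)}n=1$,
\begin{equation}\label{farest}
\dist(\gamma(\sigma),S)\geq c\,\ell^{2/3}-C(1+\sigma),\qquad\sigma\geq0.
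\end{equation}
\end{prp}

\begin{prp}\label{closed}
The set $\mathcal I$ of pairs $(s,\ell)$ for which $M_s$ contains an $\ell$-surface in $J^+(\Sigma)$ is closed in $[0,1]\times(0,\infty)$.
\end{prp}

\begin{proof}[Proof of Proposition \ref{continuity}]
We choose $\ell_1\geq\ell_0$ with $c\,\ell_1^{2/3}>C$. By Propositions \ref{open} and \ref{closed}, if $(s,\ell)\in\mathcal I$, then $(s,\ell')\in\mathcal I$ for all $\ell'\geq\ell$. Hence $(1,\ell_1)\in\mathcal I$. By \eqref{farest} with $\sigma=0$, an $\ell$-surface in $J^+(\Sigma)$ with $\ell\geq\ell_1$ does not touch $\Sigma$. So the set of $s$ with $(s,\ell_1)\in\mathcal I$ is open, by Proposition \ref{open}. It is also closed, and therefore contains $0$. It remains to increase $\ell$ again.
\end{proof}

\subsection{Proof of Proposition \ref{open}}\label{secopen}
Under a normal variation $Nn$, the shape operator varies by $\nabla^2N-N(A^2+R_n)$. Here $R_n=R(\cdot,n)n$, which is non negative by \eqref{sign}. The linearization of $\log\det A$ is thus
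$$\mathcal PN=\tr(A^{-1}\nabla^2N)-\left(\tr A+\tr(A^{-1}R_n)\right)N.$$
This operator is elliptic and its zero order coefficient is negative. It is therefore an isomorphism from $C^{2,\frac12}(S)$ to $C^{0,\frac12}(S)$. Cauchy stability and the implicit function theorem give the nearby surfaces, which are smooth by elliptic regularity. They are convex, and they are Cauchy surfaces because they are compact, space-like and close to one. The lapse with respect to $\ell$ solves $\mathcal PN=-2/\ell$, so it is positive by the maximum principle.\qed

\subsection{Proof of Proposition \ref{far}}\label{secfar}
We integrate \eqref{ham} over $S$. The Gauss-Bonnet formula gives
$$\ell^{-2}|S|=\int_S\mu-2\pi\chi(\Sigma).$$
The integral is the sum of the energies $-\ps pn$ of the particles. So it is at least $m\mathcal N$. On $S$, Lemma \ref{energy} and \eqref{boost} give $h_0E\leq-h\ps\xi p\leq-2h_0\Lambda\ps np$, so it is also at least $\frac1{2\Lambda}\int_\Sigma\mu$. Since $\Lambda\geq1$, we obtain in each case of \eqref{topo}
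$$|S|\geq\frac{c\,\ell^2}\Lambda.$$

For an upper bound, let $\Pi:\Sigma\to S$ be the smooth map which follows the normal geodesics. The points whose geodesic is a longest one up to $S$ are mapped onto $S$. At such a point, the component of $d\Pi(v)$ orthogonal to the geodesic is a Jacobi field. The other component is time-like, and only decreases the length of $d\Pi(v)$. There is no focal point before $S$, and the initial mean curvature is at most $2/h_0$. By the Raychaudhuri equation and \eqref{sign}, the Jacobian of $\Pi$ is then at most $(h/h_0)^2$. Hence $|S|\leq\Lambda^2|\Sigma|$, and $\Lambda\geq c\,\ell^{2/3}$.

The longest geodesic from $\Sigma$ to $S$ has length $h_0(\Lambda-1)$. The function $\varphi=h_0(\Lambda-1)-d$ is non negative on $\Sigma$. It vanishes at the foot of this geodesic, where $\zeta=n$. Lemma \ref{harnack} with $Q=\Omega=\Sigma$ now gives \eqref{farest}.\qed

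\subsection{Proof of Proposition \ref{closed}}\label{secclosed}
We first bound $\Lambda$. Let $S\subset J^+(\Sigma)$ be an $\ell$-surface. At a maximum of $h$ on $S$, Lemma \ref{support} applied to the geodesics of $S$ gives $\xi=n$ and $hA\leq\Id$. Therefore
\begin{equation}\label{hmax}
h_0\Lambda\leq\ell,
\end{equation}
and Proposition \ref{apriori} applies with uniform constants when $\ell$ is bounded.

Next we bound $A$. Estimates of this kind in two dimensions go back to Heinz \cite{heinz}, see also Labourie \cite{lab}. We give a direct proof. As in \cite{cho}, the test function depends on a principal direction.

\begin{lm}\label{ctwo}
If $\ell$ stays in a compact subset of $(0,\infty)$, the shape operators of the $\ell$-surfaces in $J^+(\Sigma)$ are uniformly bounded.
\end{lm}
\begin{proof}
We rescale so that $\ell=1$. Away from the umbilic points, let $\ep^{-1}>\ep$ be the eigenvalues of $A$. Let $e_1,e_2$ be corresponding unit eigenvectors, and let $\theta^1,\theta^2$ be the dual forms. With $\eta^1=\ep^{-1}\theta^1$ and $\eta^2=\ep\theta^2$ we have
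\begin{equation}\label{frame}
Dn=\eta^1e_1+\eta^2e_2,\qquad De_1=\omega e_2+\eta^1n,\qquad De_2=-\omega e_1+\eta^2n.
\end{equation}
Set $J_i=\ps{R(e_1,e_2)n}{e_i}$, and let $\kappa=\mathbf G(n,n)-1$ be the Gauss curvature of $S$. The structure equations are
\begin{align*}
d\theta^1&=\omega\wedge\theta^2,&d\eta^1&=\omega\wedge\eta^2+J_1\,\theta^1\wedge\theta^2,&d\omega&=-\kappa\,\theta^1\wedge\theta^2,\\
d\theta^2&=-\omega\wedge\theta^1,&d\eta^2&=-\omega\wedge\eta^1+J_2\,\theta^1\wedge\theta^2.
\end{align*}
We evaluate them on the basis $X=\ep e_1$, $Y=e_2$, which is dual to $\eta^1,\theta^2$. We write $\omega_X=\omega(X)$, $\omega_Y=\omega(Y)$ and $\ep=\tanh z$. The equations for $\eta^1$ and $\theta^2$ give
$$[X,Y]=-\ep(\omega_X+J_1)X-\ep\,\omega_YY.$$
The equations for $\theta^1=\ep\eta^1$ and $\eta^2=\ep\theta^2$ then give
\begin{equation}\label{codazzi}
\omega_X=-Yz+J_1\sinh^2z,\qquad\omega_Y=Xz-J_2\sinh z\cosh z.
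\end{equation}

We set $\mathcal L=X^2+Y^2$, and $|d\phi|^2=(X\phi)^2+(Y\phi)^2$ for any function $\phi$. By Proposition \ref{apriori}, the frame $(n,e_1,e_2)$, $\kappa$ and the $J_i$ are bounded. Consider a point where $z+|dz|\leq1$. By \eqref{frame} and \eqref{codazzi}, the derivatives of the frame along $X$ and $Y$ are bounded there, and so is $|dJ_i|$. Differentiating \eqref{codazzi}, we find
$$X\omega_X+Y\omega_Y=-[X,Y]z+O(z+|dz|),\qquad X\omega_Y-Y\omega_X=\mathcal Lz+O(z+|dz|).$$
The equation for $d\omega$ says that $X\omega_Y-Y\omega_X=\omega([X,Y])-\kappa\ep$. Hence
\begin{equation}\label{Lz}
|\mathcal Lz|+|X\omega_X+Y\omega_Y|\leq C(z+|dz|).
\end{equation}

We now use the bounded function $a=\ps U{e_1}$, which is defined up to sign. We have
$$Xa=\ps Un+\omega_X\ps U{e_2}+\ep\ps{D_{e_1}U}{e_1},\qquad Ya=\omega_Y\ps U{e_2}+\ps{D_{e_2}U}{e_1}.$$
So $|da|\leq C(1+|dz|)$ where $z\leq1$. Since $|\ps Un|\geq1$, and in view of \eqref{Lz}, there is $\delta>0$ such that
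\begin{equation}\label{La}
|da|\geq\tfrac12\quad\text{and}\quad|\mathcal La|\leq C\qquad\text{where }z+|dz|\leq\delta.
\end{equation}

Let $b$ be a large constant and let $\Phi=\ln z-\cosh(ba)$. This function tends to $+\infty$ at the umbilic points, so it has a minimum unless $S$ is totally umbilic. Suppose that $\inf z$ is very small in terms of $b$. Since $a$ is bounded, $z$ is then also very small at the minimum of $\Phi$. There $dz=zb\sinh(ba)\,da$, so $|dz|\leq C_bz(1+|dz|)$, and we get $z+|dz|\leq\delta$. By \eqref{Lz} and \eqref{La},
\begin{align*}
0\leq\mathcal L\Phi&=\frac{\mathcal Lz}z-\frac{|dz|^2}{z^2}-b^2\cosh(ba)|da|^2-b\sinh(ba)\mathcal La\\
&\leq C+C\frac{|dz|}z-\frac{|dz|^2}{z^2}-\left(\frac{b^2}4-Cb\right)\cosh(ba).
\end{align*}
The sum of the first three terms is at most $C+C^2/4$, and $C$ does not depend on $b$. For $b$ large this is a contradiction. Thus $z$, and with it $\ep$, is bounded below.
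\end{proof}

Let $(s_k,\ell_k)\in\mathcal I$ converge to $(s,\ell)$, and let $S_k\subset M_{s_k}$ be corresponding surfaces. They may touch $\Sigma$. We therefore take as initial surface the parallel surface $\Sigma_-$ at a small fixed distance $\delta_0$ in the past of $\Sigma$. Its data converge by Cauchy stability. Proposition \ref{apriori}, inequality \eqref{hmax} and Lemma \ref{ctwo} apply to the regions $\mathcal R_k$ between $\Sigma_-$ and $S_k$, with constants independent of $k$.

The flow of $U$ identifies $\mathcal R_k$ with $\{0\leq t\leq w_k(x)\}\subset\R\times\Sigma$, where $w_k$ is smooth and $C^{-1}\leq w_k\leq C$. The coordinate vector fields satisfy the linear equation $D_U\partial_i=D_{\partial_i}U$. So they are bounded, and the determinant of $(U,\partial_1,\partial_2)$ is bounded below. Their successive covariant derivatives satisfy the same equation, with source terms made of lower derivatives and of derivatives of $U$ and $R$. By induction they are all bounded. In these coordinates, $\mathbf g$, $\mathbf g^{-1}$ and $f$ are therefore bounded with all their derivatives.

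The bounds on $n$ and $A$ give a $C^2$ bound for $w_k$, and show that $\det A=\ell_k^{-2}$ is a uniformly elliptic equation for $w_k$. Differentiating it once, we see that $\partial_iw_k$ solves a linear uniformly elliptic equation with bounded right-hand side. In two dimensions this bounds $\partial_iw_k$ in $C^{1,\alpha'}$ for some $\alpha'>0$ (see \cite{gt}, Theorem 12.4). Schauder estimates then bound all the derivatives of $w_k$.

We replace $t$ by $t/w_k$ and extract a subsequence. We obtain a smooth solution on $[0,1]\times\Sigma$ with space-like boundary. Its bottom carries the data of $\Sigma_-\subset M_s$. Its top $S$ satisfies $A\geq0$ and $\det A=\ell^{-2}$. A compact time-like arc of the limit is time-like in $\mathcal R_k$ for large $k$, so its length is uniformly bounded. Hence every inextendible time-like curve runs from the bottom to the top.

We attach to both boundaries a local development of their data. The result is a globally hyperbolic development of $\Sigma_-$, so it embeds into $M_s$, and $S$ is an $\ell$-surface there. The normal geodesics of $\Sigma_-$ stay in $\mathcal R_k$ for a length $\delta_0$. This passes to the limit and gives $S\subset J^+(\Sigma)$. Thus $(s,\ell)\in\mathcal I$.\qed

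\section{Proof of Theorem \ref{maincomp}}\label{seccomp}
We construct a family of data to which Proposition \ref{continuity} applies. Fix a non negative function $\psi\in C_c^\infty((0,\infty))$ with $\int\psi(|\bar p|)p^0d\bar p=1$. For constants $a\geq0$ and $0\leq\vartheta\leq1$, we keep the metric $g$ and set
$$A'=(1-\vartheta)A+a\Id,\qquad f'=(1-\vartheta)f+q\,\psi(|\bar p|),\qquad q=\kappa_g+\det A'-(1-\vartheta)\mu.$$
Equation \eqref{ham} holds by the choice of $q$, and both sides of \eqref{mom} are multiplied by $1-\vartheta$.

We first keep $\vartheta=0$ and increase $a$ from $0$ to a large value $a_1$. Then
$$q=a\tr A+a^2\geq0.$$
This is the only place where the sign of the mean curvature is used. We then keep $a=a_1$ and increase $\vartheta$ from $0$ to $1$. If $a_1$ is large enough, $q\geq a_1^2/2$ during this second step. So $f'\geq0$ along the whole path, and the number of particles is never smaller than $\mathcal N$. In particular \eqref{topo} is preserved. At the end of the path $A'=a_1\Id$, so $\Sigma$ is an $a_1^{-1}$-surface.

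Proposition \ref{continuity} gives $\ell$-surfaces $S_\ell\subset I^+(\Sigma)$, for all $\ell\geq\ell_1$, in the development of the original data. An inextendible causal geodesic meets $\Sigma$ and every $S_\ell$. By \eqref{farest}, the affine parameter at which it meets $S_\ell$ tends to infinity with $\ell$. It is therefore future complete.

We turn to uniqueness. Let $S$ and $S'$ be two $\ell$-surfaces, with shape operators $A$ and $A'$, and suppose that $T=\dist(S',S)>0$. Along a longest geodesic from $S'$ to $S$, we identify the normal planes by parallel transport and apply \eqref{second} to $V=(\Id+\sigma A')v$. The second variation is non positive for all $v$, which gives $A\leq A'(\Id+TA')^{-1}$. Then $\det A<\det A'$, a contradiction. Exchanging the two surfaces, we get $S=S'$.

By uniqueness and Proposition \ref{open}, the $S_\ell$ form a smooth family with positive lapse. By \eqref{farest}, each point lies in the past of some $S_\ell$. Hence they foliate $J^+(S_{\ell_1})$.\qed

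\section{Proof of Theorem \ref{mainaf}}\label{secaf}
Let $M$ be the development of the data, and let $w$ be given by Lemma \ref{exterior}. We have $w=o(\rho)$. For $\rho_1$ large, we can therefore cut off $w$ into a function $w'$, equal to $w$ for $\rho\leq\rho_1/2$ and to $0$ for $\rho\geq\rho_1$, with small gradient in between. In the cone, a causal curve through the region between the two graphs crosses both of them. So replacing $w$ by $w'$ gives another Cauchy surface $\Sigma'$ of $M$. By $\{\rho\leq\rho_2\}$ we mean the whole disc of $\Sigma'$ bounded by the circle $\rho=\rho_2$.

We use two propositions, which are proved at the end of the section.

\begin{prp}\label{closing}
For all large $L$ there is an initial data set $\Sigma'_L$, on a fixed compact surface of genus at least two, with the following properties.
\begin{enumerate}
\item It contains the disc $\{\rho\leq\frac32L\}$ of $\Sigma'$.
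\item Outside $\{\rho<L/4\}$ it is vacuum, and it converges smoothly as $L\to\infty$ once lengths are divided by $L$.
\item Its development $M_L$ has a Cauchy surface with $\tr A\geq0$.
\end{enumerate}
\end{prp}

\begin{prp}\label{uniform}
Let $S\subset I^+(\Sigma'_L)$ be a convex Cauchy surface of $M_L$, and let $\rho_2>2\rho_1$. For $L$ large, there is a constant $c_L$ such that $\varphi=c_L-\dist(\cdot,S)$ satisfies
$$\varphi\geq0\ \text{ on }\{\rho\leq\rho_2+1\},\qquad\varphi(\gamma(\sigma))\leq C(1+\sigma),$$
for every future causal geodesic with $\gamma(0)\in\{\rho\leq\rho_2\}$ and $-\ps{\dot\gamma(0)}n=1$. The constant $C$ does not depend on $L$ or $S$.
\end{prp}

Consider a future causal geodesic of $M$, starting from $\Sigma'$ with $-\ps{\dot\gamma(0)}n=1$. We choose $\rho_2>2\rho_1$ so that it starts in $\{\rho<\rho_2\}$. Let $\gamma$ be the geodesic of $M_L$ with the same initial velocity. It is future complete by Theorem \ref{maincomp}. The domain of dependence $\mathcal D_L$ of $\{\rho<L\}$ in $M_L$ embeds into $M$. It is therefore enough to show that the affine time spent by $\gamma$ in $\mathcal D_L$ tends to infinity with $L$.

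The metric induced by \eqref{cone} on the orthogonal complement of $\partial_\theta$ is $-N^2du\,dv$, where
$$N=\left(1-\frac{j^2}{\beta^2\rho^2}\right)^{-\frac12}\geq1,\qquad u=t-\rho_*,\qquad v=t+\rho_*,\qquad d\rho_*=\frac{d\rho}N.$$
The future domain of dependence of the annulus $\{\rho_2\leq\rho\leq L\}$ is the compact flat region
$$\mathcal T=\{t\geq0,\ u\leq-\rho_*(\rho_2),\ v\leq\rho_*(L)\}.$$
The geodesic $\gamma$ does not meet $\mathcal T$, since it does not start from this annulus. By Theorem \ref{maincomp}, we can choose $S$ in the future of $\Sigma'_L$ and of $\mathcal T$.

Suppose that $\gamma$ leaves $\mathcal D_L$ at a point $\gamma(\sigma)$. This point lies on an ingoing null geodesic orthogonal to the circle $\rho=L$. That null geodesic runs along $v=\rho_*(L)$ in $\mathcal T$, up to a point $x$ with $u=-\rho_*(\rho_2)$. Hence $\gamma(\sigma)\in J^+(x)$.

In the $(u,v)$ plane, we join the point $t=0$, $\rho=\rho_2+1$ to $x$ by a segment. Along it, $u$ increases by a fixed amount and $v$ by an amount of order $L$. Its lift orthogonal to $\partial_\theta$ and ending at $x$ is time-like, with length at least $c\sqrt L$. The reverse triangle inequality and Proposition \ref{uniform} give
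$$c\sqrt L\leq\varphi(x)\leq\varphi(\gamma(\sigma))\leq C(1+\sigma).$$
Letting $L\to\infty$, we obtain future completeness. If $\tr A=0$, the same argument applies after a reversal of time. Theorem \ref{mainaf} is thus reduced to the two propositions.

\begin{proof}[Proof of Proposition \ref{closing}]
\emph{The deficit angle.} We assemble around their common apex $4k$ isosceles hyperbolic triangles, with apex angle $\frac{2\pi\beta}{4k}$ and base angles $\frac\pi{4k}$. We glue the bases in the usual pattern. This gives a compact hyperbolic surface $\Sigma_*$ of genus $k$, with a single cone point of angle $2\pi\beta$. The height of the triangles tends to infinity with $k$. We fix $k\geq2$ so that the balls $\mathcal B_r$ around the cone point are embedded for $r\leq4$.

Over $\Sigma_*\setminus\mathcal B_1$, the hyperbolic charts define a flat bundle $\mathcal E$ with fiber $\R^{1+2}$, and a section $\mathbf n$, which is the position on the unit hyperboloid. Over $\mathcal B_4\setminus\mathcal B_1$ we have $\mathbf n=(\cosh r,\sinh r\cos\beta\theta,\sinh r\sin\beta\theta)$, and $\partial_t$ is a parallel section.

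\emph{The angular momentum.} We claim that the closed $\mathcal E$-valued form $j\,\partial_t\,d\theta$ on $\mathcal B_3\setminus\mathcal B_1$ extends to a closed form $\Theta$ on $\Sigma_*\setminus\mathcal B_1$. We cut it off in $\mathcal B_4\setminus\overline{\mathcal B}_3$. The differential of the result has compact support in $\Sigma_*\setminus\overline{\mathcal B}_3$. By Poincar\'e duality, it has a compactly supported primitive there if it is orthogonal to all parallel sections.

There is no non zero parallel section. Indeed, since $0<\beta<1$, a multiple $V$ of such a section would equal $\partial_t$ near $\partial\mathcal B_3$. The function $\phi=-\ps V{\mathbf n}$ would satisfy $\Delta\phi=2\phi>0$, and would equal $\cosh r$ near $\partial\mathcal B_3$. It would then have an interior maximum, which is impossible. This proves the claim.

The local primitives of $L\,d\mathbf n+\Theta$ are maps into $\R^{1+2}$. For $L$ large they are space-like immersions, and they induce vacuum data on $\Sigma_*\setminus\mathcal B_1$. As $L\to\infty$, $L^{-2}g$ tends to the hyperbolic metric and $LA$ tends to $\Id$. In particular $\tr A>0$. On $\mathcal B_3\setminus\mathcal B_1$, these data are induced in \eqref{cone} on the graph of
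$$w_L=\sqrt{L^2+\rho^2}-2L,\qquad L\sinh1\leq\rho<L\sinh3.$$
This graph crosses those of $w$ and $w'$ transversally, near $\rho=\sqrt3L$.

\emph{The junction.} Let $\psi$ be the smooth convex function equal to $\max(z,0)$ for $|z|\geq1$, with $\psi'(z)=\frac12(1+\tanh\tan\frac{\pi z}2)$ for $|z|<1$. Then $\psi_\delta(z)=\delta\psi(z/\delta)$ satisfies $\psi_\delta''\geq\delta^{-1}\psi_\delta'(1-\psi_\delta')$. We define $\Sigma'_L$ by joining $\Sigma'$ to the outer data through the graph of $\psi_{L/10}(w_L)$. The first two claims are then clear.

For the third one, we join the original surface to the outer data through the graph of
$$\tilde w=w+\psi_\delta(w_L-w).$$
With $\vartheta=\psi_\delta'(w_L-w)$, we have $d\tilde w=(1-\vartheta)dw+\vartheta\,dw_L$. The set of differentials of space-like graphs is convex, so this graph is space-like. The mean curvature $H$ of a graph is a quasilinear elliptic operator whose coefficients do not depend on $t$. Since $d(w_L-w)\neq0$ near the crossing, we get
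$$H(\tilde w)\geq(1-\vartheta)H(w)+\vartheta H(w_L)-C\vartheta(1-\vartheta)+c\,\psi_\delta''(w_L-w),$$
where $c,C>0$ may depend on $L$ but not on $\delta$. For $\delta$ small, $H(\tilde w)\geq0$.

The compact surface obtained in this way differs from $\Sigma'_L$ only over a compact annulus of the cone. Linear interpolation deforms one into the other through space-like graphs. Two close members of this family are Cauchy surfaces of the same development. By connectedness, they are all Cauchy surfaces of $M_L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniform}]
We first choose the constant so that the minimum of $\varphi$ on $\Sigma'_L$ is $0$. At a point where it is attained, Lemma \ref{support} gives $\zeta=n$. Let $\tilde\rho$ be a fixed smooth non decreasing function of $\rho$, equal to $0$ on $\{\rho\leq\rho_1\}$ and with derivative $1$ for $\rho\geq2\rho_1$. We claim that, for some $C_1$ independent of $L$ and $S$,
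\begin{equation}\label{claim}
\text{the minimum of $\varphi+C_1\tilde\rho$ on $\{\rho\leq L/2\}$ is attained at a point $y\in\{\rho\leq2\rho_1\}$.}
\end{equation}

The radial lines of $\{t=0\}$ are geodesics of \eqref{cone}. Hence $\underline\varphi(\rho)=\min_\theta\varphi(0,\rho,\theta)$ is concave and non negative on $[\rho_1,L]$. If $\varphi$ vanishes somewhere in $\{\rho\leq\rho_1\}$, then \eqref{claim} is obvious. If it vanishes somewhere in $\{\rho_1<\rho<L\}$, then $\underline\varphi\equiv0$ by concavity, and we are back to the first case.

Otherwise $\varphi$ vanishes outside $\{\rho<L\}$. We apply Lemma \ref{harnack} to $\varphi/L$ and the metric $L^{-2}\mathbf g$. We take for $Q$ the complement of $\{\rho<L/2\}$ and for $\Omega$ the complement of $\{\rho\leq L/4\}$. By the second claim of Proposition \ref{closing}, the constant is uniform, and $\underline\varphi(L/2)\leq CL$. Since $\underline\varphi(L)\geq0$, concavity shows that the slopes of $\underline\varphi$ on $[\rho_1,L/2]$ are at least $-2C$. This proves \eqref{claim} with $C_1=2C+1$.

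At $y$, Lemma \ref{support} gives $\ps\zeta X=C_1\,d\tilde\rho(X)$ for all $X$ tangent to $\Sigma'_L$. So $-\ps\zeta n$ is bounded independently of $L$ and $S$. Moreover $\varphi\geq\varphi(y)-C_2$ on $\{\rho\leq\rho_2+1\}$, where $C_2=C_1\tilde\rho(\rho_2+1)$. We now change the constant so that $\varphi(y)=C_2$. Lemma \ref{harnack}, with $Q=\{\rho\leq\rho_2\}$ and $\Omega=\{\rho<\rho_2+1\}$, gives the result, since the geometry of $M_L$ near $\Omega$ does not depend on $L$.
\end{proof}

\end{document}
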